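\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{{\bf E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\G}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\var}{\operatorname{var}}

\title{Stable and generic nonuniqueness for specifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite alphabet and every sufficiently regular modulus of
continuity that decays more slowly than $n^{-1/2}$, we show that an
open and dense set of regular specifications ($g$-functions) with that
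modulus have a continuum of ergodic Gibbs measures. At the rate
$n^{-1/2}$ the same holds on a nonempty open set. By known uniqueness
theorems, both thresholds are optimal. We also construct a monotone
specification on two letters with multiple Gibbs measures and
variation $O(\sqrt{\log\log n/n})$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $A$ be a finite alphabet with at least two letters, and let
$P(A)\subset\R^A$ be the set of probability vectors. A {\it
specification}, or $g$-function, is a map $g:A^\N\to P(A)$ which gives
the law of the next letter as a function of the past. It is {\it
regular} if its entries are bounded away from zero. A shift invariant
probability measure $\mu$ on $A^\Z$ is a {\it Gibbs measure} for $g$
if
\[
\mu(x_0=c\mid x_{-1},x_{-2},\ldots)=g(x_{-1},x_{-2},\ldots)_c
\qquad\mbox{a.s., for all } c\in A.
\]
All our specifications are continuous, and therefore have Gibbs
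measures. We use two other standard facts. If $g_j\to g$ uniformly,
then weak limits of Gibbs measures for $g_j$ are Gibbs measures for
$g$. Also, almost every ergodic component of a Gibbs measure is a
Gibbs measure.

For $f:A^\N\to\R^A$ we write $\|f\|=\sup_x\|f(x)\|_1$, and we define
the {\it variation} of $f$ by
\[
\var_n(f)=\sup\left\{\|f(x)-f(x')\|_1:\ x_{-i}=x'_{-i}
\mbox{ for } 1\le i\le n\right\}.
\]
We define $\var_n\log g$ in the same way, with the maximum norm on
$\R^A$. A function has {\it range} $n$ if it depends only on
$x_{-1},\ldots,x_{-n}$.

It goes back to Doeblin and Fortet \cite{DF} that a regular
specification with summable variation has a unique Gibbs measure; see
also Keane \cite{keane} and Walters \cite{walters}. Johansson and
\"Oberg \cite{JO} weakened the hypothesis to $\var(g)\in\ell^2$, and
Johansson, \"Oberg and Pollicott \cite{JOP} to
$\var_n(g)=o(n^{-1/2})$. More recently Berger, Conache, Johansson and
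\"Oberg \cite{BCJO} proved uniqueness for every regular $g$ with
\begin{equation}\label{eq:bcjo}
\limsup_{n\to\infty}\sqrt n\,\var_n\log g<2.
\end{equation}

In the other direction, the first regular continuous specification
with multiple Gibbs measures is due to Bramson and Kalikow \cite{BK}.
Berger, Hoffman and Sidoravicius \cite{BHS} gave, for each $p>2$, an
example on four letters with $\var(g)\in\ell^p$. An example for which
the left side of (\ref{eq:bcjo}) is finite is asked for in
\cite{BCJO}.

One may suspect that such examples are exceptional. Those of
\cite{BK} and \cite{BHS} use a spin flip symmetry and a sharp majority
rule, and Dias and Friedli \cite{DiF} showed that in the second one
uniqueness returns when the majority rule is made Lipschitz. In
equilibrium statistical mechanics, convexity of the pressure makes
uniqueness of the invariant Gibbs state generic \cite{israel}. For
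probabilistic cellular automata, however, Toom \cite{toom} and G\'acs
\cite{gacs} found coexistence that survives all small perturbations.
We show that for specifications coexistence can be stable in this
sense, and that above the rate $n^{-1/2}$ it is the typical behavior.

Put $R(n)=\lceil 2^{\sqrt n}\,\rceil$. We call a nonincreasing
sequence $v=(v_n)$ of positive numbers a {\it modulus} if
\begin{equation}\label{eq:modulus}
\inf_n v_{2n}/v_n>0\qquad\mbox{and}\qquad v_{R(n)}/v_n\to0.
\end{equation}
Examples are $n^{-\alpha}$ with $\alpha>0$, $n^{-1/2}\log\log n$ and
$1/\log n$, adjusted for small $n$. Let $\G_v$ be the set of regular
specifications with $\var_n(g)=O(v_n)$, with the topology of the norm
\[
\|f\|_v=\|f\|+\sup_{n\ge1}\var_n(f)/v_n.
\]
Let $\cO_v$ be the {\it interior} of the set of $g\in\G_v$ which have
a continuum of ergodic Gibbs measures. Our main theorem says that this
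open set is large.

\begin{thm}\label{thm:main}
Let $v$ be a modulus.
\begin{enumerate}
\item If $\sqrt n\,v_n\to\infty$, then $\cO_v$ is dense in $\G_v$.
\item If $\liminf\sqrt n\,v_n>0$, then $\cO_v$ is not empty.
\end{enumerate}
\end{thm}

Both parts are sharp. If $\sqrt n\,v_n$ is bounded, then
(\ref{eq:bcjo}) holds in a neighborhood of the uniform i.i.d.\
specification, so $\cO_v$ is not dense. If $\sqrt n\,v_n\to0$, then
$\cO_v$ is empty by \cite{JOP}.

At the critical rate we can say more. The stable examples can be
placed next to a prescribed specification, and they withstand
subcritical perturbations of any size.

\begin{thm}\label{thm:critical}
Let $g_0$ be a regular specification with $\var_n(g_0)=o(1/\log n)$,
and let $\epsilon>0$. There is a regular specification $g_1$ with
\[
\|g_1-g_0\|\le\epsilon\qquad\mbox{and}\qquad
\var_n(g_1-g_0)\le10^5n^{-1/2}\quad\mbox{for all } n,
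\]
such that every regular specification $g$ with
$\var_n(g-g_1)=o(n^{-1/2})$ has a continuum of ergodic Gibbs measures.
\end{thm}

In particular no external field, and no other modification of finite
range that preserves regularity, restores uniqueness for $g_1$. Taking
$g_0$ i.i.d.\ gives the example asked for in \cite{BCJO}. It also
follows that for every $p>2$ nonuniqueness is dense among the regular
specifications with $\var(g)\in\ell^p$, in the norm
$\|g\|+\|\var(g)\|_p$.

A specification on $\{-1,+1\}$ is {\it monotone} if the probability of
$+1$ is nondecreasing in each letter of the past. It is asked in
\cite{BHS} whether a monotone regular specification with multiple
Gibbs measures can have its variation in some $\ell^p$. A separate
construction comes within a factor $\sqrt{\log\log n}$ of the critical
rate.

\begin{thm}\label{thm:monotone}
There is a monotone regular specification on $\{-1,+1\}$ which has
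multiple Gibbs measures and satisfies
$\var_n(g)=O\big(\sqrt{\log\log n/n}\,\big)$.
\end{thm}

\noindent{\bf Remark.} Theorem \ref{thm:main} is false without a
regularity assumption on $v$. We show in Section \ref{sec:drops} that
uniqueness is generic whenever $\inf v_{n+1}/v_n=0$, even if
$\sqrt n\,v_n\to\infty$.

\section{Construction}\label{sec:construct}

In this section and the next we fix a modulus $v$, a number
$\theta\in(0,\frac12]$ with $v_{2n}\ge\theta v_n$ for all $n$, and a
specification $g_0$. We assume that
\begin{equation}\label{eq:standing}
\liminf_{n\to\infty}nv_n^2>10^5\qquad\mbox{and}\qquad
\var_{R(n)}(g_0)=o(v_n).
\end{equation}
Let $K\ge1$ be any integer with $\theta^K\le v_1$. For $k\ge K$ put
\[
a_k=\theta^k,\qquad N_k=\max\{n:v_n\ge a_k\}.
\]
Since $v_{N_k}\ge a_k>v_{N_k+1}\ge v_{2N_k}\ge\theta v_{N_k}$, we have
\begin{equation}\label{eq:scales}
N_{k+1}\ge2N_k,\qquad \theta v_{N_k}\le a_k\le v_{N_k},\qquad
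a_k^2N_k\ge10^5\ \mbox{ for large } k.
\end{equation}

We will define a function $\phi$, to be added to $g_0$. It is a sum
over the levels $k\ge K$, and level $k$ does three things:
\begin{enumerate}
\item It reads from the past a finite binary word $H_k$, its
signature.
\item It chooses one of four messages, which says how to take a step
from an earlier value of $H_{k-1}$ towards an earlier value of
$H_{k+1}$.
\item It sends the message by giving the next letter a bias of size
$a_k$, whose sign is looked up in a table.
\end{enumerate}
The use of weak biases to pass information down a hierarchy of scales
comes from \cite{BK,BHS}. At the critical rate the probability of
misreading a level does not tend to zero. For this reason a level
sends only a correction to the signature below it, so that a
misreading costs a bounded number of steps. Stability comes from the
tables. They will be chosen at random, like the codes used against a
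jammer in information theory \cite{BBT}.

We begin with the set of signatures. Let $\T$ be the tree of finite
words in $0$ and $1$, in which each word is joined to its two
extensions by one digit. Its root is the empty word. A {\it branch} at
a vertex $y$ is a connected component of $\T\setminus\{y\}$, so there
are at most three branches at $y$.

Let $M$ be the set of four {\it moves}: stay, append $0$, append $1$,
and erase the last digit (which does nothing at the root). We write
$y\cdot m$ for the result of applying $m$ to $y$. The move {\it from
$y$ towards $y'$} is ``stay'' if $y=y'$. Otherwise it is the move that
takes $y$ to the next vertex on the path to $y'$.

\begin{defn}
The {\bf median} of a finite list of vertices is the longest word
which is a prefix of more than half of the entries.
\end{defn}
Of any two words with this prefix property, one is a prefix of the
other, so the median is well defined. Each branch at the median
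contains at most half of the entries.

If $f$ is a function of the past and $x\in A^\Z$, we write $f(t)$ for
$f(x_{t-1},x_{t-2},\ldots)$. Fix a vector $\chi\in\R^A$ which is $+1$
at one letter, $-1$ at another, and $0$ at the rest. For each $k\ge K$
fix a {\it table} $h_k:M\times A^{N_k}\to\{-1,+1\}$, and put
\[
\xi_k(m,t)=h_k(m;x_{t-1},\ldots,x_{t-N_k}).
\]
The tables will be chosen in Subsection \ref{subsec:good}. Let
$B_k(t)$ be the interval of integers $[t-N_k,t)$.

\begin{defn}\label{def:signature}
The {\bf signatures} $H_k(t)\in\T$ are defined by induction on $k$.
Let $H_{K-1}(t)$ be the root. For $k\ge K$ put
\[
Y_k(s)=H_{k-1}(s-2N_{k+1}),
\]
and let $C_k(t)$ be the median of $(Y_k(s))_{s\in B_k(t)}$. The {\bf
score} of a branch $W$ at $C_k(t)$ is
\begin{equation}\label{eq:score}
S_k(W,t)=\frac1{a_kN_k}\sum_{s\in B_k(t)}\
\sum_{m:\,Y_k(s)\cdot m\in W}\chi(x_s)\,\xi_k(m,s).
\end{equation}
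If exactly one branch has a score greater than $5/8$, then $H_k(t)$ is
the neighbor of $C_k(t)$ in that branch. Otherwise $H_k(t)=C_k(t)$.
\end{defn}
The word $H_k(t)$ is a function of the past which involves only the
tables $h_K,\ldots,h_k$. Its length is at most $k$.

\begin{defn}
The {\bf message} $m_k(s)$ is the move from $Y_k(s)$ towards
$H_{k+1}(s-2N_{k+1})$.
\end{defn}

Finally we put
\begin{equation}\label{eq:phi}
\phi_k(s)=\tfrac12\,a_k\,\xi_k(m_k(s),s)\,\chi,\qquad
\phi=\sum_{k\ge K}\phi_k .
\end{equation}
The entries of $\phi_k$ sum to zero, and $\|\phi_k\|=a_k$.

\subsection{Continuity}

The variation of $\phi$ is small because each level looks back only a
bounded number of scales beyond its own.

\begin{lemma}\label{lem:cont}
For every choice of the tables, $H_k$ has range $5N_{k+1}$ and
$\phi_k$ has range $N_{k+5}$. Moreover
\[
\|\phi\|\le2\theta^K\qquad\mbox{and}\qquad
\var_n(\phi)\le4\theta^{-5}v_n\quad\mbox{for all } n.
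\]
\end{lemma}

\begin{proof}
Suppose that $H_{k-1}$ has range $5N_k$, as it does for $k=K$. Then
everything in Definition \ref{def:signature} is determined by the last
$N_k+2N_{k+1}+5N_k\le5N_{k+1}$ letters before $t$. This proves the
first claim. It follows that $\phi_k$ has range
$2N_{k+1}+5N_{k+2}\le N_{k+5}$.

The bound on $\|\phi\|$ is a geometric sum. Only the levels with
$N_{k+5}>n$ contribute to $\var_n(\phi)$. If $k$ is the first of them,
then $v_n\ge a_{k+5}=\theta^5a_k$, and
$\var_n(\phi)\le\sum_{j\ge k}2a_j\le4a_k$.
\end{proof}

\section{Multiple measures}\label{sec:mult}

This section is devoted to the following lemma.

\begin{lemma}\label{lem:main}
The tables can be chosen so that for every $\varrho>0$ there is a
$\delta>0$ with this property: if all entries of a specification $g$
are at least $\varrho$ and
\begin{equation}\label{eq:close}
\limsup_{n\to\infty}\frac{\var_n(g-g_0-\phi)}{v_n}<\delta,
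\end{equation}
then $g$ has a continuum of ergodic Gibbs measures.
\end{lemma}

We first deduce our first two theorems from it.

\begin{proof}[Proof of Theorems \ref{thm:main} and
\ref{thm:critical}]
Let $v$ be as in Theorem \ref{thm:main}, and let $g_0\in\G_v$ have
entries at least $3\varrho$. Take $\lambda>0$ with
$\liminf n(\lambda v_n)^2>10^5$. Then $\lambda v$ is a modulus with
the same $\theta$, and $\lambda v$ and $g_0$ satisfy
(\ref{eq:standing}) by (\ref{eq:modulus}). Apply Lemmas \ref{lem:cont}
and \ref{lem:main} to them, with $K$ so large that
$2\theta^K\le\min(\varrho,\lambda)$. We get $g_0+\phi\in\G_v$ and
\[
\|\phi\|_v\le(1+4\theta^{-5})\lambda .
\]
Every $g\in\G_v$ with $\|g-g_0-\phi\|_v<\min(\varrho,\delta\lambda)$
meets the conditions of Lemma \ref{lem:main}. Hence
$g_0+\phi\in\cO_v$. If $\sqrt n\,v_n\to\infty$, then $\lambda$ can be
arbitrarily small, so $\cO_v$ is dense.

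For Theorem \ref{thm:critical} take $v_n=400n^{-1/2}$ and
$\theta=\frac12$. The hypothesis on $g_0$ gives (\ref{eq:standing}),
and $4\theta^{-5}\cdot400<10^5$. So $g_1=g_0+\phi$ has the required
properties when $K$ is large.
\end{proof}

To prove Lemma \ref{lem:main} we will find, for every infinite binary
word $\omega$, a Gibbs measure under which $H_k(0)$ converges to
$\omega$. In Subsection \ref{subsec:good} we choose tables for which
the scores are accurate in each of a large but finite number of model
situations. In Subsection \ref{subsec:faithful} we transfer this to
every $g$ that satisfies (\ref{eq:close}). In Subsection
\ref{subsec:last} we show that the signatures follow $\omega$.

We use two concentration inequalities (see \cite{mcd}). Suppose that a
martingale starts at $0$ and has $n$ increments, each of which, given
the past, lies in an interval of length $d$. By the Azuma--Hoeffding
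inequality, its absolute value reaches $\tau$ with probability at most
$2\exp(-2\tau^2/(nd^2))$. Suppose next that a function of independent
variables changes by at most $c_u$ when the variable with index $u$ is
changed. By McDiarmid's inequality, it exceeds its mean by $\tau$ with
probability at most $\exp(-2\tau^2/\sum_uc_u^2)$.

\subsection{Good levels}\label{subsec:good}

It suffices to treat $\varrho\in\{\frac12,\frac13,\ldots\}$. Given
$\varrho$, put $\eta=10^{-5}\varrho$, choose an integer $i\ge1$ with
$2^{-i}\log|A|\le\varrho\eta/4$, and put
\[
\delta=\eta\,\theta^{i+1}/2 .
\]
When a level $k>K$ is fixed we abbreviate
\begin{gather*}
a=a_k,\qquad N=N_k,\qquad\Lambda=a^2N,\qquad R=R(N),\\
\ell=\lfloor\eta N\rfloor,\qquad r=\lceil2^{-i}N\rceil,\qquad
I=[-N-\ell,0),\qquad J=\{j\ge k-1:N_j\le R\}.
\end{gather*}
All asymptotic statements refer to $k\to\infty$. By (\ref{eq:modulus})
and (\ref{eq:scales}) we have $v_R=o(a)$. So we may assume that $k$ is
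large enough that $N_{k+4}<R$, and also that $a\le\varrho/8$ and
$\Lambda\ge10^5$. Note that $|J|\le1+\log_2R$.

Let $g_0'$ be the specification of range $R$ obtained from $g_0$ by
replacing all letters beyond distance $R$ by a fixed letter. Let $D$
be a $1/N$-net, of size polynomial in $N$, in the set of vectors of
$\R^A$ which have sum zero and $\ell^1$ norm at most $3$.

\begin{defn}\label{def:scenario}
A {\bf scenario} at level $k$ consists of
\begin{enumerate}
\item values for the $R$ letters that precede $I$,
\item a move $m_{j,s}$ for every $j\in J$ and $s\in I$, and
\item a function $\beta':A^\N\to D$ of range $r$.
\end{enumerate}
\end{defn}

Given a scenario, we define for $s\in I$
\begin{equation}\label{eq:p}
p(s)=g_0'(s)+\beta'(s)+\sum_{K\le j\le k-2}\phi_j(s)
+\frac12\sum_{j\in J\setminus\{k\}}a_j\,\xi_j(m_{j,s},s)\,\chi .
\end{equation}
Every term has range $R$, so $p(s)$ is a function of the letters of
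$I$ before $s$. Its entries sum to one, and it does not involve the
table $h_k$. We call the scenario {\it admissible} if all entries of
$p(s)$ are at least $\varrho/2$, for all $s\in I$ and all values of
those letters.

An admissible scenario gives two measures on $A^I$. Under $\prob^0$
the letters are drawn in order, and $x_s$ has the conditional law
$p(s)$. The measure $\prob^1$ is defined in the same way, except that
for $s\in B_k(0)$ the conditional law is
\[
p(s)+\tfrac12\,a\,\xi_k(m_{k,s},s)\,\chi .
\]
The vertices $Y_k(s)$, $s\in B_k(0)$, depend only on letters in
$[-5N_{k+1},-2N_{k+1})$ and on tables below level $k$. So they are
determined by the scenario, and so is $C_k(0)$. Let $\cE$ be the event
that for some branch $W$ at $C_k(0)$
\[
\Big|S_k(W,0)-\frac1N\#\{s\in B_k(0):Y_k(s)\cdot m_{k,s}\in W\}\Big|
>\frac18 .
\]

\begin{defn}
Level $k$ is {\bf good} if $\prob^1(\cE)\le8e^{-\Lambda/2048}$ in every
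admissible scenario.
\end{defn}

\begin{lemma}\label{lem:good}
If the entries of the tables are independent fair signs, then almost
surely all but finitely many levels are good.
\end{lemma}

\begin{proof}
Condition on all tables other than $h_k$. This determines which
scenarios are admissible, and their measures $\prob^0$. Fix an
admissible scenario, and put $\tau=e^{-\Lambda/2048}$.

For $x\in A^I$ and an array of signs $e=(e(m,s))_{m\in M,\,s\in
B_k(0)}$ let
\[
\Phi(x,e)={\bf 1}_{\cE}\prod_{s\in B_k(0)}
\left(1+\frac{a\,e(m_{k,s},s)\,\chi(x_s)}{2\,p(s)_{x_s}}\right),
\]
where the scores in $\cE$ are computed with $e$ in place of $\xi_k$.
Then $0\le\Phi\le\Gamma$, where $\Gamma=e^{aN/\varrho}$. Writing
$U_s=(x_{s-1},\ldots,x_{s-N})$ we have
\begin{equation}\label{eq:quenched}
\prob^1(\cE)=\E^0\,\Phi\big(x,(h_k(m;U_s))_{m,s}\big).
\end{equation}

Under $\prob^0$ each letter takes a prescribed value with conditional
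probability at most $1-\varrho/2$. For $s\in B_k(0)$ the $\ell$ most
recent letters of $U_s$ lie in $I$. Put $\gamma=(1-\varrho/2)^\ell$.
Revealing these letters one at a time we get, for all $u\in A^N$ and
all $s'<s$ in $B_k(0)$,
\begin{equation}\label{eq:windows}
\prob^0(U_s=u)\le\gamma\qquad\mbox{and}\qquad
\prob^0(U_s=U_{s'})\le\gamma .
\end{equation}
We have $\gamma\le e^{1-\varrho\eta N/2}$, while $\Gamma$ and $1/\tau$
are $e^{o(N)}$ because $a\to0$.

We first bound the mean of (\ref{eq:quenched}) over $h_k$. Let $e$ be
an array of independent fair signs, independent of $x\sim\prob^0$.
Then the mean of $\Phi(x,e)$ is the probability of $\cE$ in the
following variant of $\prob^1$: at each time $s\in B_k(0)$ we toss
four new signs $e(m,s)$, and then draw $x_s$ from
$p(s)+\frac12a\,e(m_{k,s},s)\chi$. Given the past and the new signs,
$\chi(x_s)$ has mean $\langle p(s),\chi\rangle+a\,e(m_{k,s},s)$. Hence
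the term
\[
\sum_{m:\,Y_k(s)\cdot m\in W}\chi(x_s)\,e(m,s),
\]
which lies in $[-4,4]$, has mean
$a\,{\bf 1}\{Y_k(s)\cdot m_{k,s}\in W\}$ given the past. By the
Azuma--Hoeffding inequality for each of the branches, the mean of
$\Phi(x,e)$ is at most
\[
3\cdot2\exp\left(-\frac{2(aN/8)^2}{64N}\right)=6\tau .
\]
For every $x$ for which the words $U_s$ are distinct, the array
$(h_k(m;U_s))$ has the law of $e$. So by (\ref{eq:windows}) the mean
of (\ref{eq:quenched}) is at most $6\tau+\Gamma N^2\gamma$, which is
at most $7\tau$ for large $k$.

Next we bound the fluctuations. The vectors $h_k(\cdot\,;u)$, $u\in
A^N$, are independent. Changing one of them changes
(\ref{eq:quenched}) by at most $\Gamma\pi_u$, where $\pi_u$ is the
$\prob^0$ probability that $U_s=u$ for some $s\in B_k(0)$. We have
$\sum_u\pi_u\le N$, and $\pi_u\le N\gamma$ by (\ref{eq:windows}). By
McDiarmid's inequality, the probability that (\ref{eq:quenched})
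exceeds $8\tau$ is at most
\[
\exp\left(-\frac{2\tau^2}{\Gamma^2N^2\gamma}\right)
\le\exp\left(-e^{\varrho\eta N/2-o(N)}\right).
\]
This bound depends neither on the scenario nor on the other tables.

By the choice of $i$, the number of scenarios is at most
\[
|A|^R\cdot4^{2N|J|}\cdot|D|^{|A|^r}
\le\exp\left(e^{\varrho\eta N/4+o(N)}\right).
\]
So for large $k$ the probability that level $k$ is not good is at most
$e^{-N_k}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

There are only countably many values of $\varrho$. We now fix tables
for which the conclusion of Lemma \ref{lem:good} holds for all of
them.

\subsection{Faithful points}\label{subsec:faithful}

Fix $\varrho$ and a specification $g$ as in Lemma \ref{lem:main}, and
put $\beta=g-g_0-\phi$. The entries of $\beta$ sum to zero and
$\|\beta\|\le3$. The functions $g_0$, $\phi$ and $\beta$ are
continuous, and hence so is $g$.

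Let $\omega\in\{0,1\}^\N$, and write $\omega|_n$ for its prefix of
length $n$. We feed $\omega$ into the hierarchy at a high level $L$.
That is, we redefine the message $m_L(s)$ to be the move from $Y_L(s)$
towards $\omega|_{L+1}$. The other messages and all the signatures
remain the same functions of the past as before. From now on $m_j$ and
$\phi_j$ refer to the messages after this change, and we put
\[
g^L=g_0+\beta+\sum_{j\ge K}\phi_j,\qquad Z_k(s)=Y_k(s)\cdot m_k(s).
\]
Then $\|g^L-g\|\le2a_L$. So for large $L$ the function $g^L$ is a
continuous specification. Let $\mu^L$ be a Gibbs measure for it.

\begin{defn}
A point $t$ is {\bf $k$ faithful} if for every branch $W$ at $C_k(t)$
\[
\Big|S_k(W,t)-\frac1{N_k}\#\{s\in B_k(t):Z_k(s)\in W\}\Big|\le\frac18 .
\]
\end{defn}

\begin{lemma}\label{lem:faithful}
There is a $k_1\ge K$, which does not depend on $\omega$ or $L$, such
that for $k_1<k\le L$
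\[
\mu^L\big(\,0\mbox{ is not $k$ faithful}\mid x_s,\ s<-2N_k\big)
\le\frac1{20000}\qquad\mbox{a.s.}
\]
\end{lemma}

\begin{proof}
We use the notation of Subsection \ref{subsec:good}, and take $k$
large enough to be good. Condition on all letters before $I$, and let
${\bf Q}$ be the conditional law of the letters in $I$. As
$I\subset[-2N,0)$, it is enough to prove the bound for ${\bf Q}$.

We describe a scenario. Its letters are the ones we conditioned on.
For $j\ge k-1$ and $s\in I$ we have $s-2N_{j+1}<-2N$, so the message
$m_j(s)$ is determined by the conditioning. We take $m_{j,s}=m_j(s)$.
We obtain $\beta'$ by truncating $\beta$ to range $r$ and rounding to
$D$. In this scenario $\cE$ is the event that $0$ is not $k$ faithful.

The levels with $N_j>R$ have $a_j\le v_R$, so their total size is at
most $2v_R$. Comparing $g^L$ with (\ref{eq:p}) we get, for all
$s\in I$ and all values of the letters in $I$,
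\[
\|g^L(s)-p(s)-\phi_k(s)\|_1\le
\var_r(\beta)+\frac1N+\var_R(g_0)+2v_R .
\]
For large $k$, by (\ref{eq:close}) and (\ref{eq:scales}),
\[
\var_r(\beta)\le\delta v_r\le\delta\theta^{-i}v_N\le\eta a/2 .
\]
The other three terms are $o(a)$ by (\ref{eq:modulus}),
(\ref{eq:standing}) and (\ref{eq:scales}). Therefore, for large $k$,
\begin{equation}\label{eq:remainder}
\|g^L(s)-p(s)-\phi_k(s)\|_1\le\eta a .
\end{equation}
In particular the entries of $p(s)$ are at least
$\varrho-4a\ge\varrho/2$, so the scenario is admissible.

By (\ref{eq:remainder}), the transition probabilities of ${\bf Q}$ and
$\prob^1$ differ in $\ell^1$ by at most $2a$ at the first $\ell$ times
of $I$, and by at most $\eta a$ at the last $N$ times. Those of
$\prob^1$ are at least $\varrho/4$. For probability vectors $q,q'$ we
have $\sum_cq_c^2/q'_c=1+\sum_c(q_c-q'_c)^2/q'_c$. Applying this at
each time gives
\[
\E^1\left[\Big(\frac{d{\bf Q}}{d\prob^1}\Big)^2\right]
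\le\exp\left(\frac4\varrho\,(4a^2\ell+\eta^2a^2N)\right)
\le e^{20\eta\Lambda/\varrho}=e^{\Lambda/5000}.
\]
Level $k$ is good and $\Lambda\ge10^5$. So by the Cauchy--Schwarz
inequality
\[
{\bf Q}(\cE)\le\left(8e^{-\Lambda/2048}\,e^{\Lambda/5000}\right)^{1/2}
\le3e^{-14}<\frac1{20000}.
\]
None of the conditions that we put on $k$ involved $\omega$ or $L$.
\end{proof}

We now measure how far a vertex has advanced towards $\omega$. Let
$|y\wedge\omega|$ be the length of the longest common prefix of $y$
and $\omega$, and put
\[
F(y)=100^{\,|y|-2|y\wedge\omega|}.
\]
Every vertex has exactly one neighbor at which $F$ is smaller by a
factor of $100$, namely the one in the direction of $\omega$. At the
other neighbors $F$ is larger by the same factor. Consequently, once
$F$ increases along a simple path, it keeps increasing.

\begin{lemma}\label{lem:tree}
\mbox{}
\begin{enumerate}
\item\label{item:step} If $m$ is the move from $y$ towards $y'$, then
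$F(y\cdot m)\le F(y)/100+F(y')$.
\item\label{item:always} For every $t$,
$F(H_k(t))\le\frac{200}{N_k}\sum_{s\in B_k(t)}F(Y_k(s))$.
\item\label{item:faithful} If $t$ is $k$ faithful, then
$F(H_k(t))\le\frac4{N_k}\sum_{s\in B_k(t)}F(Z_k(s))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{item:step} is clear if $y=y'$. Otherwise either the move
divides $F$ by $100$, or $F$ increases along the whole path from $y$
to $y'$.

For the other parts, note that $F\ge F(y)$ outside the branch at $y$
that points to $\omega$. Suppose that every branch at $y$ contains at
most a fraction $1-\alpha$ of some list. Then $\alpha F(y)$ is at most
the average of $F$ over the list. For the list $(Y_k(s))$ and
$y=C_k(t)$ we can take $\alpha=\frac12$. Since
$F(H_k(t))\le100F(C_k(t))$, part \ref{item:always} follows.

For part \ref{item:faithful} it remains to check that every branch at
$H=H_k(t)$ contains at most $3/4$ of the list $(Z_k(s))$. If no score
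exceeds $5/8$, then $H=C_k(t)$, and this follows from faithfulness.
Suppose that a branch $W$ has a score above $5/8$. Then $W$ contains
more than half of the list. So there is only one such branch, and $H$
is the neighbor of $C_k(t)$ in $W$. One branch at $H$ is
$\T\setminus W$, which contains less than half of the list. The others
lie in $W\setminus\{H\}$. If $Z_k(s)\in W\setminus\{H\}$, then
$Y_k(s)\in W$, and this happens for at most half of the times $s$
because $C_k(t)$ is the median.
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}\label{subsec:last}

Fix $\omega$ and $L>k_1$. Put $u_k=\E_{\mu^L}F(H_k(0))$ for
$k_1\le k\le L$, and $u_{L+1}=F(\omega|_{L+1})=100^{-L-1}$.

Let $k_1<k\le L$. By stationarity and part \ref{item:step} of Lemma
\ref{lem:tree}, the mean of $F(Z_k(s))$ is at most
$u_{k-1}/100+u_{k+1}$. We bound $F(H_k(0))$ by part
\ref{item:faithful} of that lemma when $0$ is $k$ faithful, and by
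part \ref{item:always} when it is not. The vertices $Y_k(s)$,
$s\in B_k(0)$, are determined by the letters before $-2N_k$. So Lemma
\ref{lem:faithful} gives
\[
u_k\le4\left(\frac{u_{k-1}}{100}+u_{k+1}\right)
+\frac{200}{20000}\,u_{k-1}
=\frac{u_{k-1}}{20}+4u_{k+1}.
\]
For $w_k=10^ku_k$ this reads
\[
w_k\le\tfrac12w_{k-1}+\tfrac25w_{k+1}.
\]
Hence the maximum of $w_k$ over $k_1\le k\le L+1$ is attained at an
end point. We have $w_{L+1}\le1$, and $w_{k_1}\le1000^{k_1}$ because
$|H_{k_1}(0)|\le k_1$. Therefore
\begin{equation}\label{eq:decay}
\E_{\mu^L}F(H_k(0))\le1000^{k_1}\,10^{-k}\qquad(k_1\le k\le L).
\end{equation}

Let $\mu_\omega$ be a weak limit point of $\mu^L$ as $L\to\infty$.
Since $g^L\to g$ uniformly, $\mu_\omega$ is a Gibbs measure for $g$.
Each $H_k$ has finite range, so (\ref{eq:decay}) holds for
$\mu_\omega$ and all $k\ge k_1$. Thus $F(H_k(0))\to0$ almost surely.
As $F(y)\ge100^{-|y\wedge\omega|}$, the event
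\[
\big\{\,|H_k(0)\wedge\omega|\to\infty\,\big\}
\]
has probability one under $\mu_\omega$, and so also under almost every
ergodic component of $\mu_\omega$. These events are disjoint for
different $\omega$. We have found a different ergodic Gibbs measure
for each $\omega\in\{0,1\}^\N$. \qed

\section{Sequences with sudden drops}\label{sec:drops}

The space $\G_v$ makes sense for any nonincreasing positive sequence
$v$. The next result shows that (\ref{eq:modulus}) cannot simply be
deleted from Theorem \ref{thm:main}.

\begin{prop}
If $\inf_nv_{n+1}/v_n=0$, then the specifications with a unique Gibbs
measure form a residual subset of $\G_v$. In particular $\cO_v$ is
empty.
\end{prop}

\begin{proof}
Let $f$ be the indicator of a cylinder in $A^\N$ and let $m\ge1$.
Consider the set of $g\in\G_v$ such that $|\mu(f)-\mu'(f)|<2/m$ for
all Gibbs measures $\mu,\mu'$. It is open, as one sees by taking weak
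limits. The space $\G_v$ is open in a closed affine subspace of a
Banach space, so by Baire's theorem it suffices to show that this set
is dense.

Let $g\in\G_v$. Choose a large $n$ for which $v_n/v_{n-1}$ is small,
and let $g'$ be a truncation of $g$ to range $n$. Then
$\|g-g'\|\le\epsilon$, where $\epsilon=\|g\|_vv_n$. For
$0\le r\le2m\epsilon$ consider the Markov decision process on $A^n$
with reward $f$, in which a controller moves mass $r/2$ in $g'(x)$
from one letter to another. Every policy gives an irreducible chain.
By the average reward optimality equation for such processes
\cite[Section 8.4]{put}, there are $\lambda(r)\in[0,1]$ and a function
$V_r$ of range $n$ with
\begin{multline*}
\lambda(r)+V_r(x)=f(x)+\sum_cg'(x)_cV_r(cx)\\
+\frac r2\left(\max_cV_r(cx)-\min_cV_r(cx)\right).
\end{multline*}
Here $cx$ is the past $x$ followed by the letter $c$.

Let $\beta(x)$ move mass $(r+\epsilon)/2$ from a minimizing letter to
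a maximizing one, and let $\mu$ be a Gibbs measure for $g+\beta$. The
right side above is at most
$f(x)+\sum_c(g+\beta)(x)_cV_r(cx)$. Integrating against $\mu$ gives
$\lambda(r)\le\mu(f)$. Since $\|g+\beta-g'\|\le r+2\epsilon$, the
equation for $r+2\epsilon$ gives $\mu(f)\le\lambda(r+2\epsilon)$ in
the same way. For some $r\in\{0,2\epsilon,\ldots,2(m-1)\epsilon\}$ we
have $\lambda(r+2\epsilon)-\lambda(r)\le1/m$, and then $g+\beta$ is in
our set. Finally $\beta$ has range $n$, so
$\|\beta\|_v\le2m\epsilon+4m\epsilon/v_{n-1}$, which is as small as we
wish.
\end{proof}

\section{A monotone specification}\label{sec:monotone}

In this section $A=\{-1,+1\}$ and we prove Theorem
\ref{thm:monotone}. The notation is independent of the earlier
sections. Each letter is poured into a row of buckets, which pay it
back slowly as a bias on later letters. The linear urn of Hammond and
Sheffield \cite{HS} also pays back every letter in full, but it is not
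regular. We obtain regularity by giving the buckets finite capacities.

For $k\ge K$ put
\[
T_k=256^k,\qquad Q_k=512\sqrt{T_k\log k},\qquad a_k=Q_k/T_k,
\]
where $K\ge3$ is so large that $\sum_{k\ge K}a_k\le\frac12$. Then
\[
a_k/16\le a_{k+1}\le a_k/8\qquad\mbox{and}\qquad
\sum_{j<k}Q_j\le Q_k/15 .
\]
Bucket $k$ has a content $q_k(t)\in[-Q_k,Q_k]$. When the letter $x_t$
arrives we put $i_K(t)=x_t$, and then for $k=K,K+1,\ldots$ in turn
\begin{align*}
y_k&=(1-1/T_k)\,q_k(t)+i_k(t),\\
q_k(t+1)&=\max(-Q_k,\min(y_k,Q_k)),\\
i_{k+1}(t)&=y_k-q_k(t+1).
\end{align*}
So the overflow of each bucket goes into the next.

Both $q_k(t+1)$ and $i_{k+1}(t)$ are nondecreasing functions of $y_k$,
and their sum is $y_k$. So if $\Delta$ denotes the difference between
two runs that read the same letter at time $t$, then
\[
|\Delta q_k(t+1)|+|\Delta i_{k+1}(t)|
\le(1-1/T_k)|\Delta q_k(t)|+|\Delta i_k(t)| .
\]
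Summing over the buckets, we see that $\sum_{j\le k}|\Delta q_j|$
shrinks by a factor of $1-1/T_k$ or better. We may therefore start
with empty buckets at time $-n$ and let $n\to\infty$. This defines
$q_k$ as an odd, nondecreasing function of the past, with
$\var_n(q_k)\le3Q_ke^{-n/T_k}$.

Let $g$ give the letters $\pm1$ the probabilities $(1\pm b)/2$, where
\[
b=\sum_{k\ge K}q_k/T_k .
\]
Then $g$ is monotone and regular. If $T_h\le n<T_{h+1}$ with $h\ge K$,
then
\[
\var_n(g)\le3\sum_{k\ge K}a_ke^{-n/T_k}
\le3a_h\Big(1+\sum_{j\ge0}16^je^{-256^j}\Big)
=O\Big(\sqrt{\frac{\log\log n}n}\,\Big).
\]
The next lemma completes the proof of Theorem \ref{thm:monotone}.

\begin{lemma}
The specification $g$ has multiple Gibbs measures.
\end{lemma}

\begin{proof}
Let $\mu^L$ be a Gibbs measure for the specification obtained by
replacing $b$ with
\[
b^L=\sum_{K\le k\le L}q_k/T_k+\sum_{k>L}a_k .
\]
Let $G_k$ be the event that
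\[
\Big|\sum_{s=u}^{t-1}\big(x_s-b^L(s)\big)\Big|\le Q_k/4
\qquad\mbox{whenever } -2T_{k+1}\le u<t\le0 .
\]
By the Azuma--Hoeffding inequality, $G_k$ fails with probability at
most
\[
2\exp\left(-\frac{(Q_k/8)^2}{4T_{k+1}}\right)=2k^{-4}.
\]
We claim that on $G_K\cap\cdots\cap G_L$, for $K\le k\le L$,
\begin{equation}\label{eq:full}
q_k(t)\ge Q_k/2\qquad\mbox{for all } t\in[-T_{k+1},0].
\end{equation}

We argue by downward induction on $k$. Put
$d_k=b^L-\sum_{j\le k}q_j/T_j$. For $s\in[-2T_{k+1},0]$ we have
\[
d_k(s)\ge\frac{a_{k+1}}2-\sum_{j>k+1}a_j\ge\frac{a_{k+1}}4
\ge\frac{a_k}{64}.
\]
The first inequality is immediate for $k=L$, and follows from
(\ref{eq:full}) at level $k+1$ otherwise. The sum
$\Sigma_k=\sum_{j\le k}q_j$ satisfies
\[
\Sigma_k(s+1)-\Sigma_k(s)=\big(x_s-b^L(s)\big)+d_k(s)-i_{k+1}(s),
\]
and $i_{k+1}(s)\le0$ unless $q_k(s+1)=Q_k$. Let
$-2T_{k+1}\le u\le t\le0$, and suppose that $q_k<Q_k$ at all times in
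$(u,t]$. Since $|\Sigma_k-q_k|\le Q_k/15$, we get
\begin{equation}\label{eq:climb}
q_k(t)-q_k(u)\ge\frac{(t-u)a_k}{64}-\frac{Q_k}4-\frac{2Q_k}{15}.
\end{equation}
Now let $t\in[-T_{k+1},0]$. For $u=t-T_{k+1}$ the right side of
(\ref{eq:climb}) exceeds $3Q_k$, whereas the left side is at most
$2Q_k$. So there is a last time $u\in(t-T_{k+1},t]$ with $q_k(u)=Q_k$.
Applying (\ref{eq:climb}) to this $u$ gives (\ref{eq:full}).

Thus the closed event $\{q_K(0)\ge Q_K/2\}$ has $\mu^L$ probability at
least $1-\sum_{k\ge3}2k^{-4}>0.9$. The same bound holds for any weak
limit point $\mu$ of $\mu^L$, and $\mu$ is a Gibbs measure for $g$.
Since $b$ is odd, the image of $\mu$ under $x\mapsto-x$ is a Gibbs
measure as well. It gives that event probability at most $0.1$.
\end{proof}

\section{Two open problems}\label{sec:open}

Our results identify the critical rate for stable nonuniqueness, but
not the critical constant. The constant in Theorem \ref{thm:critical}
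is far from the one in (\ref{eq:bcjo}), and we have not determined the
best constant in (\ref{eq:bcjo}), which is asked about in
\cite{JOP,BCJO}. One can also ask whether stability has a price.

\begin{question}
Let $v_n=n^{-1/2}$. Is the infimum of $\limsup\sqrt n\,\var_n\log g$
over $\cO_v$ equal to its infimum over all $g\in\G_v$ with multiple
Gibbs measures?
\end{question}

In Section \ref{sec:monotone} the factor $\sqrt{\log\log n}$ makes the
failure probabilities of the levels summable. The construction of
Section \ref{sec:construct} does not need this, but it is not
monotone.

\begin{question}
Is the order $\sqrt{\log\log n/n}$ in Theorem \ref{thm:monotone}
optimal for monotone specifications?
\end{question}

\begin{thebibliography}{99}

\bibitem{BCJO} N. Berger, D. Conache, A. Johansson and A. \"Oberg,
Doeblin measures: uniqueness and mixing properties, arXiv:2303.13891.

\bibitem{BHS} N. Berger, C. Hoffman and V. Sidoravicius, Nonuniqueness
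for specifications in $\ell^{2+\epsilon}$, {\it Ergodic Theory Dynam.
Systems} 38 (2018), 1342--1352 (preprint 2003).

\bibitem{BBT} D. Blackwell, L. Breiman and A. J. Thomasian, The
capacities of certain channel classes under random coding, {\it Ann.
Math. Statist.} 31 (1960), 558--567.

\bibitem{BK} M. Bramson and S. Kalikow, Nonuniqueness in
$g$-functions, {\it Israel J. Math.} 84 (1993), 153--160.

\bibitem{DiF} J. C. A. Dias and S. Friedli, Uniqueness vs.\
non-uniqueness in complete connections with modified majority rules,
arXiv:1309.7550.

\bibitem{DF} W. Doeblin and R. Fortet, Sur des cha\^\i nes \`a
liaisons compl\`etes, {\it Bull. Soc. Math. France} 65 (1937),
132--148.

\bibitem{gacs} P. G\'acs, Reliable cellular automata with
self-organization, {\it J. Stat. Phys.} 103 (2001), 45--267.

\bibitem{HS} A. Hammond and S. Sheffield, Power law P\'olya's urn and
fractional Brownian motion, {\it Probab. Theory Related Fields} 157
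(2013), 691--719.

\bibitem{israel} R. B. Israel, {\it Convexity in the Theory of Lattice
Gases}, Princeton University Press, 1979.

\bibitem{JO} A. Johansson and A. \"Oberg, Square summability of
variations of $g$-functions and uniqueness of $g$-measures, {\it Math.
Res. Lett.} 10 (2003), 587--601.

\bibitem{JOP} A. Johansson, A. \"Oberg and M. Pollicott, Unique
Bernoulli $g$-measures, {\it J. Eur. Math. Soc.} 14 (2012),
1599--1615.

\bibitem{keane} M. Keane, Strongly mixing $g$-measures, {\it Invent.
Math.} 16 (1972), 309--324.

\bibitem{mcd} C. McDiarmid, On the method of bounded differences, in
{\it Surveys in Combinatorics, 1989}, Cambridge University Press,
148--188.

\bibitem{put} M. L. Puterman, {\it Markov Decision Processes}, Wiley,
1994.

\bibitem{toom} A. L. Toom, Stable and attractive trajectories in
multicomponent systems, in {\it Multicomponent Random Systems},
Dekker, 1980, 549--575.

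\bibitem{walters} P. Walters, Ruelle's operator theorem and
$g$-measures, {\it Trans. Amer. Math. Soc.} 214 (1975), 375--387.

\end{thebibliography}

\end{document}
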